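\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\hdim}{\dim_H}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\lm}{\mathcal L^d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bfm}{\mathbf m}
\newcommand{\cg}{\mathcal G}

\begin{document}
\title[Moving parallelepiped targets]{The theorems of Khintchine, Schmidt and Jarn\'ik for moving parallelepiped targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

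\begin{abstract}
Let $\mathcal P=\{P_q\}_{q\ge1}$ be a sequence of parallelepipeds, or of arbitrary convex sets, in $[0,1)^d$, and put
\[W(\mathcal P)=\{\bx\in\T^d:q\bx\in P_q \pmod 1\text{ for infinitely many }q\}.\]
Nothing is assumed about the positions or orientations of the $P_q$. We prove that if their volumes are non-increasing, then $W(\mathcal P)$ has full Lebesgue measure exactly when the sum of the volumes diverges. Moreover, for almost every $\bx$ the number of hits obeys Schmidt's asymptotic formula, with an error of square-root size up to logarithms. For $d=1$ this proves the conjecture of Hauke and Ram\'irez that Khintchine's theorem holds for a moving target. We also obtain a zero--infinity law for the Hausdorff measure of $W(\mathcal P)$. The main new tool says that arbitrarily shifted fractions can nearly coincide only at few points.
\end{abstract}
\maketitle

\section{Introduction}

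Metric Diophantine approximation begins with Khintchine's theorem \cite{Kh}. If $\psi$ is non-increasing, then the inequality $\|qx\|<\psi(q)$ has infinitely many solutions $q\in\N$ for almost no or almost every $x$, according as $\sum\psi(q)$ converges or diverges. Here $\|\cdot\|$ is the distance to the nearest integer. Sz\"usz \cite{Sz} proved the same for $\|qx-\gamma\|<\psi(q)$, Schmidt \cite{Sc60,Sc64} counted the solutions, and Jarn\'ik \cite{Ja} found the analogue for Hausdorff measure. These theorems describe the visits of the sequence $qx$ to a target that shrinks around a fixed point. They were the model for the shrinking target problem of Hill and Velani \cite{HV}, in which $qx$ is replaced by an orbit $T^nx$; see \cite{HHL} for a survey.

On the dynamical side, the targets have since been allowed to move and to rotate. For products of $\beta$-transformations, Li, Liao, Velani and Zorin \cite{LLVZ} proved a counting theorem for very general targets, and computed the dimension for hyperrectangles with sides parallel to the axes. He \cite{He1} then determined the dimension for an arbitrary sequence of parallelepipeds. It is natural to ask for the same freedom in the classical problem. Call a convex subset of $\R^d$ a \emph{target} if it lies in a translate of $[0,1)^d$. For a sequence $\mathcal P=\{P_q\}_{q\ge1}$ of targets, let
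\[A_q=\{\bx\in\T^d:q\bx\in P_q+\Z^d\},\qquad W(\mathcal P)=\limsup_{q\to\infty}A_q,\]
where $\T^d=\R^d/\Z^d$, and let
\[S(\bx,N)=\#\{q\le N:\bx\in A_q\}.\]

Here a difficulty appears that expanding dynamics does not have: $A_q$ and $A_r$ can be strongly correlated whenever $q$ and $r$ have a large common factor. Summed over $q<r$, these correlations cost a factor equal to the number of divisors of $r$. For a fixed centre one avoids the loss by discarding fractions that are far from reduced. When the centre depends on $q$, there is no evident notion of a reduced fraction. Hauke and Ram\'irez \cite{HR} conjectured that Khintchine's theorem nevertheless holds for
\begin{equation}\label{eq:moving}
\|qx-\gamma_q\|<\psi(q),
\end{equation}
whatever the sequence $\{\gamma_q\}$. Michaud and Ram\'irez \cite{MR} proved this under an extra divergence hypothesis, and also when $\gamma_q$ takes finitely many values. We know of no earlier proof of the full conjecture. Since a target may be a thin slab, the conjecture is contained in the problem for parallelepipeds in every dimension.

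In this paper we solve the problem for all convex targets, in quantitative form. Call $\psi\colon\N\to(0,\infty)$ \emph{regular} if there is a constant $K\ge1$ such that
\begin{equation}\label{eq:reg}
\psi(r)\le K\psi(q)\qquad\text{whenever }q\le r\le 2q.
\end{equation}
Every positive non-increasing function is regular. Write $\lm$ for Lebesgue measure.

\begin{thm}\label{t:count}
Let $\psi\colon\N\to(0,1]$ be regular and put $\Psi(N)=\sum_{q\le N}\psi(q)$. Let $\mathcal P$ be any sequence of targets with $\lm(P_q)\le\psi(q)$. Then for every $\varepsilon>0$ and almost every $\bx\in\T^d$,
\[S(\bx,N)=\sum_{q\le N}\lm(P_q)+O\Big(\Psi(N)^{1/2}\big(\log(\Psi(N)+3)\big)^{5/2+\varepsilon}\Big).\]
\end{thm}

Taking $\psi(q)=\lm(P_q)$, and using the Borel--Cantelli lemma in the convergence case, we get the following.

\begin{cor}\label{c:kh}
If $q\mapsto\lm(P_q)$ is non-increasing, or is regular, then
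\[\lm(W(\mathcal P))=\begin{cases}0&\text{if }\sum_q\lm(P_q)<\infty,\\ 1&\text{if }\sum_q\lm(P_q)=\infty.\end{cases}\]
In particular, let $\psi$ be non-increasing with $\sum\psi(q)=\infty$, and let $\{\gamma_q\}$ be any real sequence. Then \eqref{eq:moving} has infinitely many solutions for almost every $x$.
\end{cor}

We turn to Hausdorff measure. For a non-degenerate parallelepiped $P$, let $a_1\ge\dots\ge a_d>0$ be the singular values of the matrix formed by its edge vectors. For a hyperrectangle these are the sidelengths. For $0<s<d$ and $k=\lfloor s\rfloor$, the singular value function is
\[\varphi^s(P)=a_1\cdots a_k\,a_{k+1}^{s-k}.\]

\begin{thm}\label{t:jarnik}
Let the targets $P_q$ be non-degenerate parallelepipeds and let $0<s<d$. If $q\mapsto\varphi^s(P_q)$ is regular, then
\[\mathcal H^s(W(\mathcal P))=\begin{cases}0&\text{if }\sum_q q^{d-s}\varphi^s(P_q)<\infty,\\ \infty&\text{if }\sum_q q^{d-s}\varphi^s(P_q)=\infty.\end{cases}\]
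Consequently, if each singular value of $P_q$ is non-increasing in $q$, then $\hdim W(\mathcal P)$ is the infimum of the $s\in(0,d)$ for which the series converges, and is $d$ if there is no such $s$.
\end{thm}

\begin{rem}
Schmidt's theorem \cite{Sc64} gives the error $O(\Psi^{1/2+\varepsilon})$ for products of nested intervals. Gallagher's zero--one law \cite{Ga} concerns targets anchored at the origin and adapted to the axes. The dimension results of Rynne \cite{Ry} and of Wang and Wu \cite{WW} concern hyperrectangles with sides parallel to the axes. In our theorems the only condition linking different targets is on one number, the volume or the value of $\varphi^s$.
\end{rem}

\begin{rem}
Neither regularity nor convexity can be dropped from Corollary \ref{c:kh}. For regularity, take the product of the counterexample of Duffin and Schaeffer \cite{DS} with $[0,1)^{d-1}$. For convexity, let $d=1$ and, for $2^k\le q<2^{k+1}$, let $P_q$ be the preimage of an arc of length $2^{-k}$ under multiplication by $(2^{k+1})!/q$. The volumes are non-increasing and have divergent sum. But $A_q$ depends only on $k$, so $W(\mathcal P)$ is null.
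\end{rem}

\begin{rem}
Our overall plan is that of Schmidt \cite{Sc60,Sc64}: remove a small part of each $A_q$, then estimate a variance. What is new is the way of finding the part to remove. Proposition \ref{p:key} shows that, however the fractions with denominator $q$ are shifted, their very close encounters with fractions of coprime denominator occupy few points. These points play the role of the non-reduced fractions. The proof borrows a counting step from dependent random choice \cite{FS} and the self-correction argument of Blum, Luby and Rubinfeld \cite{BLR}. It is elementary.
\end{rem}

We illustrate the results with two examples.

\begin{exmp}
Let $\{\gamma_q\}$ be arbitrary. For almost every $x$, the number of $3\le q\le N$ with
\[\|qx-\gamma_q\|<\frac1{q\log q}\]
is $2\log\log N+O((\log\log N)^{1/2+\varepsilon})$. Since Theorem \ref{t:count} allows empty targets, there are still infinitely many solutions for almost every $x$ if $q$ is confined to a given set of positive lower density.
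\end{exmp}

\begin{exmp}
Let $d=2$, $0\le a\le b$ and $a+b>1$. Let $P_q$ be a rectangle with sidelengths $q^{-a}/2$ and $q^{-b}/2$, with any centre and rotated by any angle $\theta_q$. By Theorem \ref{t:jarnik},
\[\hdim W(\mathcal P)=\min\Big\{\frac{3+b-a}{1+b},\ \frac3{1+a}\Big\},\]
and the Hausdorff measure in this dimension is infinite. In contrast with the examples of \cite{He1}, the angles have no effect.
\end{exmp}

The paper is arranged as follows. Section \ref{s:pre} contains estimates for convex targets and two standard lemmas. Section \ref{s:key} treats near coincidences of shifted fractions. Theorems \ref{t:count} and \ref{t:jarnik} are proved in Sections \ref{s:count} and \ref{s:jarnik}.

\section{Convex targets}\label{s:pre}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ depending at most on $d$, $K$ and $s$.

Let $P$ be a target of positive volume. Its \emph{lattice width} $w(P)$ is the least length of the interval $\bfm\cdot P=\{\bfm\cdot\bp:\bp\in P\}$ over $\bfm\in\Z^d\setminus\{0\}$. The minimum is attained, and every minimizer is primitive.

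\begin{lem}\label{l:lattice}
Let $P$ be a target of volume $v>0$, let $n\in\N$ and $\by\in\R^d$, and put $\nu=n^{-d}\#\big(P\cap(\by+n^{-1}\Z^d)\big)$. Then
\[\nu\le v+\frac{C}{n}\qquad\text{and}\qquad\nu\lesssim v+\frac{v}{n\,w(P)}+\frac1{n^2},\]
where $C$ depends only on $d$.
\end{lem}

\begin{proof}
The cubes of side $1/n$ centred at the points counted have disjoint interiors and lie in the $\sqrt d/n$-neighbourhood of $P$. Since $P$ is convex and lies in a unit cube, Steiner's formula bounds the volume of this neighbourhood by $v+C/n$. This is the first inequality.

For the second, let $P'=n(P-\by)$ and $Z=P'\cap\Z^d$, so that $\nu=n^{-d}\#Z$. We may assume $Z\neq\emptyset$. Let $k$ be the dimension of the affine hull of $Z$. Triangulate the convex hull of $Z$, using every point of $Z$ as a vertex. Each simplex has $k$-volume at least $\Delta/k!$, where $\Delta$ is the covolume of the lattice of integer points in the affine hull. Hence
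\begin{equation}\label{eq:blich}
\#Z\le(k+1)!\,\mathrm{vol}_k(\mathrm{conv}\,Z)/\Delta .
\end{equation}

\noindent Case 1: $k=d$. Then \eqref{eq:blich} gives $\#Z\lesssim n^dv$.

\noindent Case 2: $k=d-1$. Let $\bfm$ be a primitive integer normal to the hull, so that $\Delta=|\bfm|$. The width of $P'$ in the direction of $\bfm$ is at least $n\,w(P)/|\bfm|$. Taking the cones over $\mathrm{conv}\,Z$ with apexes at the two extreme points of $\overline{P'}$ in this direction, we get
\[n^dv\ge\frac1d\,\mathrm{vol}_{d-1}(\mathrm{conv}\,Z)\,\frac{n\,w(P)}{|\bfm|}.\]
By \eqref{eq:blich}, $\#Z\lesssim n^{d-1}v/w(P)$.

\noindent Case 3: $k\le d-2$. Some projection onto $k$ coordinates is injective on $Z$, so $\#Z\le n^{d-2}$.
\end{proof}

\begin{lem}\label{l:overlap}
Let $P_q,P_r$ be targets of positive volumes $v_q,v_r$. Put $g=\gcd(q,r)$ and $r'=r/g$. Then
\begin{align}
\lm(A_q\cap A_r)&\le v_qv_r+C\frac{v_r}{r'},\label{eq:ov1}\\
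\lm(A_q\cap A_r)&\lesssim v_r\Big(v_q+\frac{v_q}{r'w(P_q)}+\frac1{r'^2}\Big).\label{eq:ov2}
\end{align}
No order between $q$ and $r$ is assumed.
\end{lem}

\begin{proof}
The set $A_r$ is parametrized bijectively by
\begin{equation}\label{eq:param}
\bx=(\bp+\bz)/r,\qquad\bp\in P_r,\quad\bz\in(\Z/r\Z)^d .
\end{equation}
In particular $\lm(A_r)=v_r$. As $\bz$ varies, $q\bz/r$ is uniformly distributed on $r'^{-1}\Z^d/\Z^d$. Therefore
\[\lm(A_q\cap A_r)=\int_{P_r}r'^{-d}\,\#\big(P_q\cap(q\bp/r+r'^{-1}\Z^d)\big)\,d\bp,\]
and Lemma \ref{l:lattice} applies.
\end{proof}

Regularity will be used mostly in the following form.

\begin{lem}\label{l:reg}
If $\psi$ satisfies \eqref{eq:reg}, then for all $g,N\in\N$,
\[\sum_{q\le N,\ g\mid q}\psi(q)\le\frac{2K\Psi(N)}g .\]
In particular, $q\psi(q)\le2K\Psi(q)$.
\end{lem}

\begin{proof}
For multiples $q$ of $g$, the intervals $(q-g/2,q]$ are disjoint. Each contains at least $g/2$ integers $n$, and these satisfy $\psi(q)\le K\psi(n)$.
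\end{proof}

Finally, we recall the lemma of G\'al--Koksma type that converts a variance bound into an asymptotic formula.

\begin{lem}[{\cite[Lemma 1.5]{Ha}}]\label{l:GK}
Let $F_q$ be non-negative measurable functions on a probability space, and let $0\le v_q\le\chi(q)$ be real numbers. Suppose that for some constant $C$ and all integers $0\le a<b$,
\[\int\Big(\sum_{a<q\le b}(F_q-v_q)\Big)^2\le C\sum_{a<q\le b}\chi(q).\]
Put $X(N)=\sum_{q\le N}\chi(q)$. Then for every $\varepsilon>0$, almost surely,
\[\sum_{q\le N}F_q=\sum_{q\le N}v_q+O\Big(X(N)^{1/2}\big(\log(X(N)+2)\big)^{3/2+\varepsilon}+\max_{q\le N}v_q\Big).\]
\end{lem}

\section{Near coincidences of shifted fractions}\label{s:key}

Let $q$ and $r$ be coprime. The shifted fractions $(a+\gamma_q)/q$ and $(b+\gamma_r)/r$ are within $1/(Gqr)$ of each other exactly when
\[|r\gamma_q-q\gamma_r-n|\le1/G,\qquad n=qb-ra.\]
The fraction with denominator $r$ that takes part is identified by $b\equiv nq^{-1}\pmod r$. There may be $\asymp N^2$ such pairs with $q,r\le N$, as happens when all $\gamma_q$ vanish. In that example, however, all the coincidences occur at $b=0$. We show that a similar concentration always takes place. In this section all constants are absolute, and $[N]=\{1,\dots,N\}$.

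\begin{prop}\label{p:key}
Let $2\le G\le N$ and $\gamma_1,\dots,\gamma_N\in\R$. Let $\cg\subset[N]^2$ be a set of coprime pairs $(q,r)$, for each of which we are given an integer $n(q,r)$ with
\[|r\gamma_q-q\gamma_r-n(q,r)|\le1/G.\]
Then
\[\#\big\{\big(r,\ n(q,r)q^{-1}\bmod r\big):(q,r)\in\cg\big\}\lesssim N^2\exp\big(-\tfrac1{25}\sqrt{\log G}\big).\]
\end{prop}

The idea is that, for a typical $r$, the function $q\mapsto n(q,r)$ respects nearly all short linear relations modulo a large divisor of $r$. Such a function is essentially linear, and then $n(q,r)q^{-1}$ is essentially constant. We prove the second implication first.

Given a small $\eta>0$, put $D=\lceil16\eta^{-2}\rceil$. A \emph{$t$-relation} in a set $A\subset[N]$ is a tuple of integers $(c_1,\dots,c_t;q_1,\dots,q_t)$ with
\[0<|c_i|\le D^3,\qquad q_i\in A,\qquad c_1q_1+\dots+c_tq_t=0.\]
A function $f$ from $A$ to an abelian group \emph{violates} the relation if $\sum c_if(q_i)\ne0$.

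\begin{lem}\label{l:linear}
Let $\eta>0$ be sufficiently small, let $N\ge\eta^{-3}$, and let $A\subset[N]$ satisfy $\#A\ge\eta N$. Let $H$ be an abelian group on which multiplication by each of $1,\dots,D$ is bijective. Suppose that $f\colon A\to H$ violates at most $\eta^{21}N^{t-1}$ of the $t$-relations in $A$, for $t=5$ and for $t=12$. Then there is $\lambda\in H$ such that $f(q)=q\lambda$ for at least $\eta N/2$ elements $q\in A$.
\end{lem}

\begin{proof}
\textbf{Step 1: representing every integer.} We claim that for each $h\in[3N]$ there is $c(h)\in[D]$ such that the set $\mathcal Q_h$ of quadruples $(q_1,q_2,q_3,q_4)\in A^4$ with
\begin{equation}\label{eq:rep}
c(h)h=q_1-q_2+D(q_3-q_4)
\end{equation}
has at least $\eta^6N^3/136$ elements.

Let $\omega(x)$ be the number of $(q,\tilde q)\in A^2$ with $q+D\tilde q=x$. Then $\sum\omega=(\#A)^2$ and $\omega\le2N/D$. The function $\sum_{j=0}^{D-1}\omega(x-jh)$ is supported on at most $4DN$ integers. By the Cauchy--Schwarz inequality,
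\[\sum_{0\le j,j'<D}\ \sum_x\omega(x-jh)\,\omega(x-j'h)\ge\frac{D(\#A)^4}{4N}.\]
The terms with $j=j'$ contribute at most $2N(\#A)^2$. By the choice of $D$, this is at most half of the right side. So for some $j>j'$ the inner sum is at least $(\#A)^4/(8DN)\ge\eta^6N^3/136$. Take $c(h)=j-j'$.

\textbf{Step 2: extending $f$.} Independently for each $h\in[3N]$, choose a quadruple uniformly from $\mathcal Q_h$ and set
\[F(h)=c(h)^{-1}\big(f(q_1)-f(q_2)+Df(q_3)-Df(q_4)\big).\]
Say that a pair $(h,h')$ of positive integers with $h''=h+h'\le3N$ \emph{fails} if $F(h)+F(h')\ne F(h'')$.

Let $h\ne h'$, and write $c,c',c''$ for $c(h),c(h'),c(h'')$. Multiply the equations \eqref{eq:rep} for $h,h',h''$ by $c'c''$, $cc''$, $-cc'$ respectively, and add. The result is a $12$-relation in $A$, and $f$ violates it if $(h,h')$ fails. This relation determines $c,c',c''$ and the three quadruples, hence also $h$ and $h'$. The three quadruples are chosen independently. Allowing also for the pairs with $h=h'$, the expected number of failing pairs is at most
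\[\eta^{21}N^{11}\big(\eta^6N^3/136\big)^{-3}+3N\lesssim\eta^3N^2 .\]
Similarly, if $q\in A$ and $F(q)\ne f(q)$, then \eqref{eq:rep} with $h=q$ is a violated $5$-relation. So the expected number of such $q$ is at most $136\eta^{15}N$.

Since $\eta$ is small, Markov's inequality lets us fix a choice for which at most $\eta^2N^2$ pairs fail, and $F(q)\ne f(q)$ for at most $\eta^2N$ elements of $A$.

\textbf{Step 3: self-correction.} Fix $h\in[N]$. For all but $2\eta^2N^2$ pairs $(x,y)\in[N]^2$ we have
\[F(x+h)+F(y)=F(x+y+h)=F(x)+F(y+h).\]
Fixing a suitable $y$, we obtain $\lambda_h\in H$ such that
\begin{equation}\label{eq:maj}
F(x+h)-F(x)=\lambda_h\quad\text{for all but $2\eta^2N$ values }x\in[N].
\end{equation}
For $h<N$ there is an $x$ such that the equality in \eqref{eq:maj} holds at each of $(x,1)$, $(x+1,h)$ and $(x,h+1)$. Hence $\lambda_{h+1}=\lambda_h+\lambda_1$, and so $\lambda_h=h\lambda_1$ for every $h\in[N]$.

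If $F(h)\neq\lambda_h$, then by \eqref{eq:maj} the pair $(x,h)$ fails for at least $N/2$ values of $x$. This can happen for at most $2\eta^2N$ values of $h$. Thus $f(q)=F(q)=q\lambda_1$ for all but $3\eta^2N$ elements of $A$.
\end{proof}

We also need a form of a classical lemma of Vinogradov.

\begin{lem}\label{l:vino}
Let $0<\theta\le1/100$, $N\ge\theta^{-2}$ and $\xi\in\R$. Suppose that $\|r\xi\|\le\theta^3$ for at least $\theta N$ values $r\in[N]$. Then there are integers $j$ and $1\le\ell\le2/\theta$ with $|\ell\xi-j|\le16\theta/N$.
\end{lem}

\begin{proof}
Two of the given values of $r$ differ by some $1\le\ell\le2/\theta$. So $\ell\xi=j+\zeta$ with $j\in\Z$ and $|\zeta|\le2\theta^3$, and we may assume $\zeta\ne0$. Each given $r$ satisfies $\|r\zeta\|\le\ell\theta^3\le2\theta^2$. The points $r\zeta$, $r\in[N]$, come this close to at most $N|\zeta|+2$ integers, and at most $4\theta^2/|\zeta|+1$ of them are this close to any one integer. Hence
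\[\theta N\le(N|\zeta|+2)\Big(\frac{4\theta^2}{|\zeta|}+1\Big)\le\frac{\theta N}2+\frac{8\theta^2}{|\zeta|},\]
which gives $|\zeta|\le16\theta/N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
We may assume that $G$ is large. Put
\[\eta=\exp\big(-\tfrac1{25}\sqrt{\log G}\big),\qquad\theta=\eta^{100},\qquad y=2/\theta,\]
so that $N\ge G\ge\eta^{-1000}$. After deleting pairs from $\cg$, we may assume that for each $r$ the residues $n(q,r)q^{-1}\bmod r$ are distinct as $q$ runs over
\[A(r)=\{q:(q,r)\in\cg\}.\]
We suppose that $\#\cg\ge4\eta N^2$ and derive a contradiction. Write $r=r^\sharp r^\flat$, where all prime factors of $r^\sharp$ are at most $y$ and all those of $r^\flat$ exceed $y$.

Let $t\in\{5,12\}$. Call a $t$-relation in $[N]$ \emph{popular} if it lies in $A(r)$ for at least $\theta N$ values of $r$. We claim that a popular relation satisfies
\begin{equation}\label{eq:pop}
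\sum_ic_i\,n(q_i,r)\equiv0\pmod{r^\flat}
\end{equation}
for every $r$ such that it lies in $A(r)$. Put $\xi=\sum c_i\gamma_{q_i}$. Since $\sum c_iq_i=0$, the terms in $\gamma_r$ cancel, and for every such $r$,
\[\Big|r\xi-\sum_ic_i\,n(q_i,r)\Big|\le\frac{12D^3}G\le\theta^3 .\]
With $j$ and $\ell$ from Lemma \ref{l:vino}, it follows that
\[\Big|jr-\ell\sum_ic_i\,n(q_i,r)\Big|\le16\theta+2\theta^2<1 .\]
The left side is an integer, so it vanishes. As $\ell\le y$ is coprime to $r^\flat$, this proves \eqref{eq:pop}.

Next we choose $r$, using three counts.

First, at least $3\eta N$ values of $r$ satisfy $\#A(r)\ge\eta N$.

Second, there are at most $(2D^3)^tN^{t-1}\le\eta^{-73}N^{t-1}$ $t$-relations in $[N]$, and each unpopular one lies in fewer than $\theta N$ of the sets $A(r)$. So for each $t$, at most $\eta^6N$ of the sets $A(r)$ contain more than $\eta^{21}N^{t-1}$ unpopular $t$-relations.

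Third, put $\sigma=1/\log y$. By Rankin's trick and Mertens' theorem,
\begin{align*}
\#\{r\le N:r^\sharp>\sqrt N\}&\le\sum_{\substack{k>\sqrt N\\ p\mid k\Rightarrow p\le y}}\frac Nk\le N^{1-\sigma/2}\prod_{p\le y}(1-p^{\sigma-1})^{-1}\\
&\lesssim N\exp\Big(-\frac{\log G}{2\log y}\Big)(\log y)^3 .
\end{align*}
Since $\log y\le\frac{101}{25}\sqrt{\log G}$, the exponential is at most $\eta^2$. So this count is at most $\eta N$.

Hence there is an $r$ with $\#A(r)\ge\eta N$ and $r^\sharp\le\sqrt N$, such that $A(r)$ contains at most $\eta^{21}N^{t-1}$ unpopular $t$-relations for $t=5,12$. Let $H=\Z/r^\flat\Z$ and $f(q)=n(q,r)\bmod r^\flat$. By \eqref{eq:pop}, $f$ violates only unpopular relations. Since $D\le y$, Lemma \ref{l:linear} applies. It gives $\lambda$ such that
\[n(q,r)q^{-1}\equiv\lambda\pmod{r^\flat}\]
for at least $\eta N/2$ elements $q\in A(r)$. These residues are distinct modulo $r$, so $\eta N/2\le r^\sharp\le\sqrt N$. This contradicts $N\ge\eta^{-1000}$.
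\end{proof}

\section{Proof of Theorem \ref{t:count}}\label{s:count}

If $\Psi$ is bounded, the theorem follows from the Borel--Cantelli lemma, so we assume $\Psi(N)\to\infty$. Put $v_q=\lm(P_q)$. Targets of volume zero affect only a null set of $\bx$. We take them to be empty and omit the corresponding indices from all pairs considered below.

For every other $q$, put $w_q=w(P_q)$. Let $\bfm_q$ be a primitive vector attaining $w_q$, with its first non-zero coordinate positive. Fix a point $\gamma_q\in\bfm_q\cdot P_q$; for omitted indices put $\gamma_q=0$.

Let $C_0\ge6400$ be large in terms of $K$, and define the non-decreasing function
\[Y(r)=\exp\big(C_0(\log(\Psi(r)+3))^2\big).\]
Note that $\Psi(r)\le Y(r)^{1/20}$ and $Y(r)\ge e^{C_0}$. For a pair $q<r$ we always write
\[g=\gcd(q,r),\quad q=gq',\quad r=gr',\quad G=\min\{g,r'\},\quad L=G^{1/20}.\]
The pair is called \emph{critical} if
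\begin{enumerate}
\item[(i)] $G>Y(r)$;
\item[(ii)] $q>r/L$;
\item[(iii)] $w_q\le L^2\psi(q)$ and $w_r\le L^2\psi(r)$;
\item[(iv)] $\bfm_q=\bfm_r$.
\end{enumerate}
Define
\[A_r'=A_r\setminus\bigcup_{q<r,\ (q,r)\text{ critical}}A_q .\]
We show that the removed parts are negligible, and that the sets $A'_r$ are nearly independent.

\subsection{The critical overlaps}

\begin{lem}\label{l:prune}
We have $\sum_r\lm(A_r\setminus A_r')<\infty$.
\end{lem}

\begin{proof}
Give the point $\bx\in A_r$ in \eqref{eq:param} the label $b(\bx)=\bfm_r\cdot\bz\bmod r$. Since $\bfm_r$ is primitive, the label is uniformly distributed. So if $r'\mid r$, the points whose label lies in a given class modulo $r'$ form a set of measure $v_r/r'$.

Let $(q,r)$ be critical, put $\bfm=\bfm_q=\bfm_r$, and let $\bx\in A_q\cap A_r$. Lift $\bx$ to $\R^d$, and write $q\bx=\tilde\bp+\tilde\bz$ and $r\bx=\bp+\bz$ with $\tilde\bp\in P_q$, $\bp\in P_r$ and $\tilde\bz,\bz\in\Z^d$. Then $r'(\tilde\bp+\tilde\bz)=q'(\bp+\bz)$, so
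\[n:=r'\,\bfm\cdot\tilde\bp-q'\,\bfm\cdot\bp=q'\,\bfm\cdot\bz-r'\,\bfm\cdot\tilde\bz\]
is an integer, and
\begin{equation}\label{eq:label}
b(\bx)\equiv nq'^{-1}\pmod{r'}.
\end{equation}
By (ii), (iii), Lemma \ref{l:reg} and (i),
\begin{equation}\label{eq:tol}
\begin{split}
|r'\gamma_q-q'\gamma_r-n|&\le r'w_q+q'w_r\le\frac{L^3(q\psi(q)+r\psi(r))}g\\
&\le\frac{4KL^3\Psi(r)}g\le4KG^{-4/5}\le G^{-1/2}.
\end{split}
\end{equation}
The last step holds because $C_0$ is large. In particular $n$ depends only on $(q,r)$, and not on $\bx$.

Now fix $Q\in\{1,2,4,\dots\}$ and $g\in\N$, and put $G_*=\min\{g,Q/g\}$. Consider the critical pairs with $Q<r\le2Q$, $\gcd(q,r)=g$ and $A_q\cap A_r\ne\emptyset$. If there are any, they satisfy $G_*\le G\le2G_*$, and hence $G_*>Y(Q)/2$.

By \eqref{eq:tol}, Proposition \ref{p:key} applies to the coprime pairs $(q',r')$ and the sequence $\gamma_g,\gamma_{2g},\dots$, with $N=\lfloor2Q/g\rfloor$ and with $G_*^{1/2}$ in place of $G$. So the number of pairs formed by an index $r$ and a residue class \eqref{eq:label} is
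\[\lesssim(Q/g)^2\exp\big(-\tfrac1{36}\sqrt{\log G_*}\big).\]
Each accounts for a subset of $A_r$ of measure $v_r/r'\le K\psi(Q)g/Q$. Summing over $g$, we obtain
\[\sum_{Q<r\le2Q}\lm(A_r\setminus A_r')\lesssim Q\psi(Q)\sum_{g:\ G_*>Y(Q)/2}\frac1g\exp\big(-\tfrac1{36}\sqrt{\log G_*}\big).\]
For each $k\ge0$, the sum of $1/g$ over those $g$ with $2^k\le G_*<2^{k+1}$ is bounded by an absolute constant. The last sum over $g$ is therefore
\[\lesssim\exp\big(-\tfrac1{40}\sqrt{\log Y(Q)}\big)\le(\Psi(Q)+3)^{-2}.\]
By \eqref{eq:reg}, $Q\psi(Q)\lesssim\sum_{Q/2<q\le Q}\psi(q)$. Summing over $Q$ gives
\[\sum_r\lm(A_r\setminus A'_r)\lesssim\sum_q\frac{\psi(q)}{(\Psi(q)+3)^2}<\infty.\qedhere\]
\end{proof}

\subsection{The remaining overlaps}

Put
\[\chi(r)=\psi(r)\sum_{g\mid r}\big(\mathbf 1_{\{g\le Y(r)\}}+g^{-1/40}\big).\]
Then $\chi\ge\psi$, and by Lemma \ref{l:reg},
\begin{equation}\label{eq:chi}
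\sum_{r\le N}\chi(r)\lesssim\Psi(N)\Big(\sum_{g\le Y(N)}\frac1g+\sum_{g\ge1}g^{-41/40}\Big)\lesssim\Psi(N)\big(\log(\Psi(N)+3)\big)^2 .
\end{equation}
The symmetry $g\leftrightarrow r/g$ of the divisors of $r$ gives
\begin{equation}\label{eq:sym}
\psi(r)\sum_{g\mid r}\big(\mathbf 1_{\{\min\{g,r/g\}\le Y(r)\}}+\min\{g,r/g\}^{-1/40}\big)\le2\chi(r).
\end{equation}

\begin{lem}\label{l:var}
For all integers $0\le a<b$,
\[\sum_{a<q<r\le b}\big(\lm(A_q'\cap A_r')-v_qv_r\big)\le C\sum_{a<r\le b}\chi(r),\]
where $C$ depends only on $d$ and $K$.
\end{lem}

\begin{proof}
For critical pairs $A'_q\cap A'_r=\emptyset$, so their terms are non-positive. For the other pairs we use $A'_q\cap A_r'\subset A_q\cap A_r$.

We first dispose of terms of the form $L^4\psi(q)\psi(r)$ for pairs satisfying (i). For fixed $r$ and $g$, we have $L^4\le g^{1/5}$ and $\Psi(r)\le g^{1/20}$. By Lemma \ref{l:reg}, the sum of these terms over $q$ is
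\[\lesssim g^{1/5}\psi(r)\Psi(r)/g\le\psi(r)g^{-3/4}.\]
Their total for fixed $r$ is thus $\lesssim\chi(r)$. We call such terms, and bounded multiples of them, \emph{harmless}.

Every non-critical pair falls under one of the following cases. Note that $G$ and $L$ depend only on $r$ and $g$, and that $r'\ge L^{20}$.

\noindent\textbf{Case 1}: (i) or (ii) fails. By \eqref{eq:ov1}, the term is at most $C\psi(r)/r'$. Fix $r$ and $g$. If (i) fails, there are at most $r'$ values of $q$. Otherwise there are at most $r'/L$. By \eqref{eq:sym}, the total for fixed $r$ is $\lesssim\chi(r)$.

\noindent\textbf{Case 2}: (i) and (ii) hold, and $w_q>L^2\psi(q)$. By \eqref{eq:ov2},
\[\lm(A_q\cap A_r)\lesssim\psi(q)\psi(r)+\frac{\psi(r)}{L^2r'}.\]
The first term is harmless. For fixed $r$ and $g$, the second sums to at most $\psi(r)/L^2$. By \eqref{eq:sym}, the total for fixed $r$ is again $\lesssim\chi(r)$.

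\noindent\textbf{Case 3}: (i) and (ii) hold, and $w_r>L^2\psi(r)$. By (ii), $q'>r'/L\ge L^{19}$. So \eqref{eq:ov2}, with $q$ and $r$ interchanged, gives
\[\lm(A_q\cap A_r)\lesssim\psi(q)\psi(r)+\frac{\psi(q)}{L^2q'}.\]
The first term is harmless. Since $L\ge\min\{g,q'\}^{1/20}$ and $L>r'/q'$, the second is at most
\[\psi(q)\min\{g,q'\}^{-1/40}\,\frac1{q'}\Big(\frac{q'}{r'}\Big)^{3/2}.\]
For fixed $q$ and $g$, its sum over $r'>q'$ is at most $2\psi(q)\min\{g,q'\}^{-1/40}$. By \eqref{eq:sym}, the total for fixed $q$ is $\lesssim\chi(q)$.

\noindent\textbf{Case 4}: (i), (ii) and (iii) hold, and $\bfm_q\ne\bfm_r$. By our normalization these two primitive vectors are linearly independent. Hence
\[\bx\mapsto(q\,\bfm_q\cdot\bx,\ r\,\bfm_r\cdot\bx)\]
is a surjective homomorphism $\T^d\to\T^2$, and it carries Haar measure to Haar measure. It maps $A_q\cap A_r$ into a product of arcs of lengths at most $w_q$ and $w_r$. So
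\[\lm(A_q\cap A_r)\le w_qw_r\le L^4\psi(q)\psi(r),\]
which is harmless.

Adding the four cases proves the lemma.
\end{proof}

\subsection{The asymptotic formula}

Let $F_q$ be the indicator function of $A_q'$. With all indices running over $(a,b]$,
\begin{multline*}
\int\Big(\sum_q(F_q-v_q)\Big)^2d\lm\\
=\sum_{q,r}\big(\lm(A'_q\cap A'_r)-v_qv_r\big)+2\Big(\sum_qv_q\Big)\sum_r\lm(A_r\setminus A'_r).
\end{multline*}
The diagonal terms of the first sum are at most $\psi(q)$. Lemma \ref{l:var} bounds its off-diagonal terms, and Lemma \ref{l:prune} bounds the last factor. So the right side is at most $C\sum_{a<q\le b}\chi(q)$, with $C$ independent of $a$ and $b$. Lemma \ref{l:GK} and \eqref{eq:chi} now give, for almost every $\bx$,
\[\sum_{q\le N}F_q(\bx)=\sum_{q\le N}v_q+O\Big(\Psi(N)^{1/2}\big(\log(\Psi(N)+3)\big)^{5/2+\varepsilon}\Big).\]
By Lemma \ref{l:prune} and the Borel--Cantelli lemma, almost every $\bx$ lies in only finitely many of the sets $A_q\setminus A_q'$. For such $\bx$ the left side differs from $S(\bx,N)$ by a bounded amount. This proves Theorem \ref{t:count}.\qed

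\section{Proof of Theorem \ref{t:jarnik}}\label{s:jarnik}

Let $k=\lfloor s\rfloor$, and let $a_1\ge\dots\ge a_d$ be the singular values of $P_q$, so that $a_1\le\sqrt d$. Since $P_q$ is an affine image of a unit cube, it contains an open hyperrectangle $R_q$ with sidelengths $b_i=a_i/\sqrt d\le1$. It is also contained in a hyperrectangle with sidelengths $\sqrt d\,a_i$.

\subsection{Upper bound of $\mathcal H^s(W(\mathcal P))$}

The parallelepiped $P_q$ can be covered by $\lesssim a_1\cdots a_k/a_{k+1}^k$ balls of diameter $a_{k+1}$. So $A_q$ can be covered by $q^d$ times as many balls of diameter $a_{k+1}/q\le\sqrt d/q$. The sum of the $s$th powers of their diameters is $\lesssim q^{d-s}\varphi^s(P_q)$. If the series in the theorem converges, then $\mathcal H^s(W(\mathcal P))=0$.

\subsection{Lower bound of $\mathcal H^s(W(\mathcal P))$}

Write $\mathcal H^s_\infty$ for Hausdorff content. For a hyperrectangle $E$ one has $\mathcal H^s_\infty(E)\gtrsim\varphi^s(E)$; see \cite[Section 3]{He1}. We also use the mass transference principle from balls to open sets. Its dimension form is due to Koivusalo and Rams \cite{KR}.

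\begin{lem}[\cite{Zh,He2}]\label{l:mtp}
Let $0<s<d$. Let $\{B_j\}$ be balls in $\T^d$ with radii tending to $0$, such that $\limsup B_j$ has full Lebesgue measure. Let $E_j\subset B_j$ be open sets with $\mathcal H^s_\infty(E_j)\ge c\,\lm(B_j)$ for some fixed $c>0$. Then $\mathcal H^s(\limsup E_j)=\infty$.
\end{lem}

As in the axis-parallel theory \cite{WW}, we thicken the short sides of the targets until a full measure statement applies. The thickened targets move and rotate, which is why Corollary \ref{c:kh} is needed.

Suppose that the series diverges, and put
\[u(q)=\min\{1,\,q^{d-s}\varphi^s(R_q)\}.\]
Since $\varphi^s(R_q)=d^{-s/2}\varphi^s(P_q)$, the function $u$ is regular and $\sum u(q)=\infty$. The continuous function $\rho\mapsto\prod_i\max\{b_i,\rho\}$ equals $1$ at $\rho=1$. At $\rho=b_{k+1}$ it equals $\varphi^s(R_q)b_{k+1}^{d-s}\le u(q)$. So there is $\rho_q\in[b_{k+1},1]$ with
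\[\prod_{i=1}^d\max\{b_i,\rho_q\}=u(q).\]
Let $\tilde R_q$ be the hyperrectangle with the same centre and axes as $R_q$ and with sidelengths $\max\{b_i,\rho_q\}$. Shrinking it about its centre by the factor $1/(2\sqrt d)$ gives a target whose volume is a constant multiple of $u(q)$. By Corollary \ref{c:kh}, almost every $\bx$ satisfies $q\bx\in\tilde R_q+\Z^d$ for infinitely many $q$.

Cover $\tilde R_q$ by finitely many Euclidean balls $B$ of radius $2\sqrt d\,\rho_q$ with centres in $\tilde R_q$. Each contains an open hyperrectangle $E\subset R_q$ with sidelengths $\min\{b_i,\rho_q\}$. Only indices $i\le k$ can have $b_i>\rho_q$, so
\[\varphi^s(E)=\varphi^s(R_q)\prod_{i=1}^d\frac{\rho_q}{\max\{b_i,\rho_q\}}=\frac{\varphi^s(R_q)\rho_q^d}{u(q)}\ge q^{s-d}\rho_q^d .\]
For all large $q$ and every $\bz\in\{0,\dots,q-1\}^d$, it follows that
\[\mathcal H^s_\infty\big((E+\bz)/q\big)\gtrsim(\rho_q/q)^d\gtrsim\lm\big((B+\bz)/q\big).\]

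List the pairs $\big((B+\bz)/q,\,(E+\bz)/q\big)$, for all large $q$, as a sequence $(B_j,E_j)$. Each $q$ contributes finitely many of them. Hence the radii tend to $0$, the set $\limsup B_j$ has full measure, and $\limsup E_j\subset W(\mathcal P)$. Lemma \ref{l:mtp} gives $\mathcal H^s(W(\mathcal P))=\infty$.

Finally, if each singular value of $P_q$ is non-increasing in $q$, then $\varphi^s(P_q)$ is regular for every $s$. The dimension formula follows from the dichotomy just proved.\qed

\end{document}
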